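# Singular oscillatory integrals with product kernels and general polynomial phases

Claude

*Autonomous unpublished manuscript*

## 1. Polynomial phases and $N(P)$

Let $P$ be a real polynomial of degree at most $d$ on $\mathbb R^n\times\mathbb R^n$, where $d\ge2$, and let $K$ be a singular kernel on $\mathbb R^n$. We study the operator
$$T_{P,K}f(x)=\int e^{iP(x,x+t)}f(x+t)K(t)\,dt .$$
Subtracting $P(x,x)$ from the phase does not change $|T_{P,K}f|$, so we assume that $P(x,x)=0$. Throughout, $1<p<\infty$, and $\|T\|_p$ is the operator norm on $L^p(\mathbb R^n)$.

### 1.1. Product kernels

Fix a splitting $\mathbb R^n=\mathbb R^{n_1}\times\dots\times\mathbb R^{n_k}$. The blocks of a point $t$ and of a multi-index $\alpha$ are written $t^\mu$ and $\alpha^\mu$, where $1\le\mu\le k$. We call $\alpha$ *pure* if it has just one nonzero block, and *mixed* if it has several.

For $L\in\mathbb R^n$, put $2^Lt=(2^{L_1}t_1,\dots,2^{L_n}t_n)$, and let $\underline L_\mu$ be the least entry of $L$ in block $\mu$. A *box of shape $L$* is a product of intervals of lengths $2^{L_h}$. We regard $j\in\mathbb R^k$ as an element of $\mathbb R^n$ by repeating each $j_\mu$ exactly $n_\mu$ times. Inequalities between vectors, maxima of vectors, and sums of a vector and a scalar are taken entrywise.

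A *normalized kernel* is a finite sum $K=\sum_{j\in\mathbb Z^k}K_j$, where $\int fK_j=\int f(2^jt)\kappa_j(t)\,dt$ and
$$\operatorname{supp}\kappa_j\subset[-1,1]^n,\qquad\|\kappa_j\|_{C^1}\le1,\qquad\int\kappa_j(t)\,dt^\mu=0\quad(1\le\mu\le k).$$
Every product kernel in the sense of Nagel, Ricci and Stein is, up to a constant factor, a distributional limit of normalized kernels [6, §2.2]. The basic example is the double Hilbert kernel $1/(t_1t_2)$.

The following results are known.

(i) If $k=1$, then $\|T_{P,K}\|_p$ has a bound independent of the coefficients of $P$. This is the theorem of Ricci and Stein [9].

(ii) If $k=2$, then $T_{P,K}$ can be unbounded. The phase $t_1t_2$ with the double Hilbert kernel is an example, which goes back to Fefferman [3].

(iii) When $P$ depends only on $x-y$, there are criteria involving parity and Newton polyhedra. See Ricci and Stein [10], Carbery, Wainger and Wright [1], Patel [8] and Kim [4]. Phases arising from the Heisenberg group are treated by Vitturi and Wright [14]; see also [16].

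(iv) Street [13] and Stein and Street [11] gave a sufficient condition for a local multiparameter singular Radon transform to be bounded for all kernels. Zhang [15] proved its necessity in the real analytic case. For our operators, this theory concerns local bounds for $T_{\lambda P,K}$ that are uniform in $\lambda$.

### 1.2. Flat pairs

Define a one-form $a$ and its exterior derivative $B$ by
$$a_h(x)=\partial_{y_h}P(x,y)\big|_{y=x},\qquad B_{hh'}=\partial_ha_{h'}-\partial_{h'}a_h .$$
Write
$$P(x,x+t)=\int_{[x,x+t]}a+Q(x,t),\qquad Q(x,t)=\sum_{2\le|\alpha|\le d}q_\alpha(x)t^\alpha, \tag{1.1}$$
where the integral is along the line segment. Any polynomial data $a$ and $q_\alpha$ can occur. Conjugating $T_{P,K}$ by a function $e^{iG}$ changes $a$ by a gradient and leaves $B$ and $Q$ unchanged.

We call a pair $(x,L)\in\mathbb R^n\times\mathbb R^n$ *flat* if, for all $\alpha,\beta,h,h'$,
$$|\partial^\beta B_{hh'}(x)|\,2^{L\cdot\beta+L_h+L_{h'}}\le1,\qquad|\partial^\beta q_\alpha(x)|\,2^{L\cdot\beta}\le|q_\alpha(x)| . \tag{1.2}$$
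Informally, on the box $R(x,L)$ with center $x$ and shape $L$, the field $B$ has bounded flux and the $q_\alpha$ are essentially constant. Flatness persists when $L$ decreases.

Given nonnegative numbers $b=(b_\alpha)$ and $L\in\mathbb Z^n$, let $\nu(b,L)$ be the number of maximal elements of
$$\mathcal D(b,L)=\{j\in\mathbb Z^k:\ j\le L,\ \ b_\alpha2^{j\cdot\alpha}\le1\text{ for all }\alpha\}.$$
We define
$$N(P)=\sup\{\nu(|q(x)|,L):\ L\in\mathbb Z^n,\ (x,L)\text{ flat}\},$$
where $|q(x)|=(|q_\alpha(x)|)_\alpha$. Thus $N(P)$ counts the maximal shapes on which $Q$ does not oscillate, within a single flat box.

### What lies ahead

Cowling, Dorofaeff, Seeger and Wright [2] showed that $\mathrm{SL}(2,\mathbb R)\ltimes\mathrm H^m$ is not weakly amenable by estimating a two-parameter oscillatory integral. They pointed out that there was no theory of the operators $T_{P,K}$ for general $P$ when $k\ge2$ [2, §3, Remark (ii)]. Failure of weak amenability has since been obtained by softer methods (Ozawa [7], Knudby [5]). Our purpose is to answer the analytic question.

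**Main Theorem.** *For every real polynomial $P$ of degree at most $d$,*
$$C^{-1}N(P)\le\sup_K\|T_{P,K}\|_p\le C\,N(P),$$
*where $K$ ranges over the normalized kernels and $C$ depends only on $n$, $d$ and $p$.*

When $k=1$ we have $N(P)=1$, and we recover (i). In general, finiteness of $N(P)$ has a simpler description. Consider the boxes $R$, of shape $J\in\mathbb Z^k$, on which $|B_{hh'}|2^{J_h+J_{h'}}\le1$ for all $h,h'$ and $|q_\alpha|2^{J\cdot\alpha}\le1$ for all pure $\alpha$. Let $\Gamma(P)$ be the supremum of $\sup_R|q_\alpha|2^{J\cdot\alpha}$ over these boxes and all mixed $\alpha$.

**Corollary 1.1.** *We have*
$$C^{-1}\log(2+\Gamma(P))\le N(P)\le C\log^{k-1}(2+\Gamma(P)).$$
*Consequently $T_{P,K}$ is bounded on $L^p$ for every product kernel $K$ if and only if $\Gamma(P)<\infty$.*

A particular kernel may have extra cancellation. We determine its effect for homogeneous kernels in two parameters.

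Let $k=2$. Suppose that $K$ is smooth where $t^1\ne0$ and $t^2\ne0$, is homogeneous of degree $-n_\mu$ in $t^\mu$, and has mean zero on each sphere $|t^\mu|=1$. Choose $\eta\in C_c^\infty(\frac14,1)$ with $\sum_{m\in\mathbb Z}\eta(2^{-m}s)=1$ for $s>0$, and put
$$K_j(t)=\eta(2^{-j_1}|t^1|)\,\eta(2^{-j_2}|t^2|)\,K(t).$$
A *truncation* of $K$ is $K^{\mathcal J}=\sum_{j\in\mathcal J}K_j$, where $\mathcal J$ is a product of two finite intervals of integers.

A *direction* is a pair $e$ of coprime positive integers. Write $\alpha\parallel e$ if $(|\alpha^1|,|\alpha^2|)$ is a multiple of $e$, and set
$$Q_e(x,t)=\sum_{\alpha\parallel e}q_\alpha(x)t^\alpha,\qquad I_e(x)=\sum_{j_2\in\mathbb Z}\int e^{iQ_e(x,t)}K_{(0,j_2)}(t)\,dt .$$
Define
$$S(P,K)=\sup\ |I_e(x)|\,\log\Big(2+\sum_{\alpha\parallel e}|q_\alpha(x)|2^{L\cdot\alpha}\Big).$$
The supremum is over all directions $e$ and all flat pairs $(x,L)$, with $L\in\mathbb Z^2$, such that $|q_\alpha(x)|2^{L\cdot\alpha}\le1$ whenever $\alpha\nparallel e$.

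**Theorem 1.2.** *With constants depending only on $K$, $\eta$, $d$ and $p$,*
$$1+\sup_{\mathcal J}\|T_{P,K^{\mathcal J}}\|_p\approx1+S(P,K).$$

For the double Hilbert kernel, $I_e=0$ unless $e_1$ and $e_2$ are both odd, in which case
$$I_e(x)=\frac{2\log2}{e_2}\ \mathrm{p.v.}\!\int\exp\Big(i\sum_{m\ge1}q_{me}(x)u^m\Big)\frac{du}u .$$
Theorem 1.2 therefore gives a parity criterion of the type in (iii) for every polynomial $P(x,y)$.

*Remarks.* (a) Let $n=k=2$ and $Q=t_1t_2$. If $B_{12}=x_1$, then the operator is unbounded for the double Hilbert kernel. If $B_{12}=x_1-x_2$, then it is bounded for every product kernel. In the second case $N(\lambda P)\approx\log\lambda$ for large $\lambda$, so boundedness cannot be detected by a condition uniform in $\lambda$.

(b) We obtain no criterion for an individual kernel when $k\ge3$, or when the kernel is not homogeneous.

(c) The use of noncommuting one-parameter Littlewood–Paley decompositions comes from Stein and Street [11]. Lemma 2.2 below is a variant of the oscillatory estimates in [9].

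*Structure of the paper.* Section 2 contains auxiliary lemmas. The upper bound in the Main Theorem is proved in Section 3, and the lower bound and Corollary 1.1 in Section 4. Section 5 is devoted to Theorem 1.2. In Section 6 we replace the bound $O(\log\log R)$ of [2] by $O(1)$, as was suggested there.

## 2. Auxiliary lemmas

**Notation.** The constants $C$ and $c>0$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$, $d$ and $p$. In Section 5 they may also depend on $K$ and $\eta$. We write $R^*$ for a fixed, sufficiently large concentric dilate of $R$. *Unit coordinates* for $R$ are obtained by translating and dilating the axes so that $R$ becomes the unit cube centered at $0$.

Let $g\neq0$ be a real polynomial of bounded degree, and let $R$ have shape $L$. Then
$$\sup_{R^*}2^{L\cdot\beta}|\partial^\beta g|\lesssim\sup_R|g|,\qquad\big|\{x\in R^*:|g(x)|\le\varepsilon\sup_R|g|\}\big|\lesssim\varepsilon^c|R|. \tag{2.1}$$
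If $\|g\|$ is the sum of the absolute values of the nonconstant coefficients of $g$, and $U$ is a convex subset of a fixed ball, then
$$\Big|\int_Ue^{ig}\chi\Big|\lesssim(1+\|g\|)^{-c}\|\chi\|_{C^1}. \tag{2.2}$$
The first inequality in (2.1) is equivalence of norms. For the others, see [12, §2].

**Lemma 2.1.** *For a box $R$ of shape $L$, put*
$$F(R)=1+\max_{h,h'}\sup_R|B_{hh'}|2^{L_h+L_{h'}},\qquad b_\alpha(R)=\sup_R|q_\alpha| .$$

*(i) Let $x_0$ be the center of $R$ and let $G(y)=\int_{[x_0,y]}a$. In unit coordinates, $a-dG$ has coefficients $O(F(R))$.*

*(ii) If $F(R)\le2^s$, then there is $x\in R$ such that $|q_\alpha(x)|\approx b_\alpha(R)$ for all $\alpha$ and $(x,L-s-C)$ is flat.*

*Proof.* In unit coordinates, $(a-dG)_h(y)=\sum_{h'}\int_0^1\theta y_{h'}B_{h'h}(\theta y)\,d\theta$, which gives (i). The sublevel estimate in (2.1) provides $x$, and the derivative estimate then gives flatness. ∎

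**Lemma 2.2.** *Let $x,y,z$ range over fixed cubes, let $\Phi(x,y,z)$ be a real polynomial of bounded degree, and let $V$ have kernel $\int e^{i\Phi(x,y,z)}\chi(x,y,z)\,dz$. Let $E$ be the sum of the absolute values of the coefficients of $\Phi$, omitting the monomials in $x$ alone and those in $y$ alone. Then*
$$\|V\|_2\lesssim(1+E)^{-c}\|\chi\|_{C^1}.$$

*Proof.* We have $\|V\|_2^4\le\operatorname{tr}\big((V^*V)^2\big)$. The trace is a scalar integral with phase
$$\Phi(x,y,z_1)-\Phi(x',y,z_2)+\Phi(x',y',z_3)-\Phi(x,y',z_4).$$
Every coefficient counted in $E$ is a nonconstant coefficient of this phase. Apply (2.2). ∎

For $b$ and $L$ as in §1.2, put
$$M(j)=\sum_\alpha b_\alpha2^{j\cdot\alpha},\qquad M_\mu(j)=\sum_{\alpha^\mu\ne0}b_\alpha2^{j\cdot\alpha}.$$
For an integer $s\ge0$, let $\mathcal A_s(b,L)$ be the set of $j\in\mathbb Z^k$ such that $j\le L+s$, $M(j)\le2^s$, and, for every $\mu$,
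$$M_\mu(j)\ge2^{-s}\quad\text{or}\quad j_\mu\ge\underline L_\mu-s .$$

**Lemma 2.3.** *(i) $\#\mathcal A_s(b,L)\lesssim(1+s)^k\nu(b,L)$.*

*(ii) If $R$ has shape $L\in\mathbb Z^n$ and $F(R)\le2^s$, then $\#\mathcal A_s(b(R),L)\lesssim(1+s)^kN(P)$.*

*(iii) If $k=2$, then at most $C(1+s)^2$ elements of $\mathcal A_s(b,L)$ satisfy $j_\mu\ge\underline L_\mu-s$ for some $\mu$.*

*Proof.* (i) If $j\in\mathcal A_s$, then $j-s\in\mathcal D(b,L)$. Choose a maximal element $j^*\ge j-s$, and fix $\mu$.

If $j_\mu\ge\underline L_\mu-s$, then $j_\mu^*\le j_\mu+s$. Otherwise some $\alpha$ with $\alpha^\mu\ne0$ satisfies $b_\alpha2^{j\cdot\alpha}\gtrsim2^{-s}$. Since $b_\alpha2^{j^*\cdot\alpha}\le1$ and $j^*\ge j-s$, we get $j_\mu^*\le j_\mu+C(1+s)$. So every $j\in\mathcal A_s$ is within distance $C(1+s)$ of a maximal element.

(ii) With $x$ as in Lemma 2.1(ii), we have $\mathcal A_s(b(R),L)\subset\mathcal A_{2s+C'}(|q(x)|,L-s-C)$. Apply (i).

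(iii) There are at most $2s+1$ choices of $j_\mu$. For the other index $\mu'$, either $|j_{\mu'}-\underline L_{\mu'}|\le s$ or $2^{-s}\le M_{\mu'}(j)\le2^s$. Since $M_{\mu'}$ at least doubles when $j_{\mu'}$ increases by one, there are $O(1+s)$ choices of $j_{\mu'}$. ∎

## 3. The basic decomposition and the upper bound

### 3.1. A twisted Littlewood–Paley decomposition

Choose a real even $\psi\in C_c^\infty(-1,1)$ with $\int\psi=0$ and $\widehat\psi(\xi)\ne0$ for $\frac12\le|\xi|\le2$. Choose a Schwartz function $\phi$, with Fourier transform supported in that set, such that $\sum_{m\in\mathbb Z}\widehat\psi(2^m\xi)\widehat\phi(2^m\xi)=1$ for $\xi\ne0$.

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis. Define
$$D_m^hf(x)=\int\exp\Big(i\int_{[x,\,x+2^mu\mathbf e_h]}a\Big)f(x+2^mu\mathbf e_h)\,\psi(u)\,du,$$
and define $\widetilde D_m^h$ in the same way using $\phi$. If $\partial_hG_h=a_h$, these are ordinary convolutions in $x_h$ conjugated by $e^{iG_h}$. In particular $D^h_m$ is self-adjoint.

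For $l\in\mathbb Z^n$, put
$$D_l=D_{l_1}^1\cdots D_{l_n}^n,\qquad f_l=\widetilde D_{l_n}^n\cdots\widetilde D_{l_1}^1f .$$
Apply the one-dimensional reproducing formula $n$ times, and likewise the $\ell^2$-valued Littlewood–Paley inequality. This gives
$$f=\sum_lD_lf_l,\qquad\Big\|\Big(\sum_l|f_l|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p . \tag{3.1}$$
The first series converges in $L^p$ as an iterated sum. The factors need not commute.

Fix $1<r<\min(p,p')$. Let $\mathfrak Mf=(\mathfrak M_{\rm str}|f|^r)^{1/r}$, where $\mathfrak M_{\rm str}$ is the strong maximal operator. We write $|l-l'|$ for the maximum norm.

**Lemma 3.1.** *Let $U_l$ be bounded operators on $L^p$ such that, for all $f$ and $g$,*
$$|\langle D_{l'}^*U_lf,g\rangle|\le A\,2^{-c|l-l'|}\int\mathfrak Mf\,\mathfrak Mg . \tag{3.2}$$
*Then every finite sum $\sum_lU_lf_l$ has $L^p$ norm at most $CA\|f\|_p$.*

*Proof.* Pair the sum with $g=\sum_{l'}D_{l'}g_{l'}$. By (3.2) and the Cauchy–Schwarz inequality, the pairing is at most
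$$CA\int\Big(\sum_l(\mathfrak Mf_l)^2\Big)^{1/2}\Big(\sum_{l'}(\mathfrak Mg_{l'})^2\Big)^{1/2}.$$
Now use the Fefferman–Stein maximal inequality in each variable, and (3.1) for $p$ and $p'$. ∎

We shall verify (3.2) one box at a time. Suppose that the kernel of $1_RV$ is supported in $R\times R^*$ and is $O(|R|^{-1})$, and that $\|1_RV\|_2\le\varepsilon$. In unit coordinates, interpolation bounds the $L^r\to L^{r'}$ norm of $1_RV$ by $C\varepsilon^c$. Hence
$$|\langle1_RVf,g\rangle|\lesssim\varepsilon^c\int_R\mathfrak Mf\,\mathfrak Mg . \tag{3.3}$$

### 3.2. The local estimate

Write $T_j=T_{P,K_j}$, and set
$$V=D_{l'}^*T_jD_l,\qquad L=\max(l,l',j).$$
Let $R$ be a box of shape $L$. Write $F=F(R)$, and form $M=M(j)$ and $M_\mu=M_\mu(j)$ using $b=b(R)$. Let $\sigma$ be the least integer $s\ge0$ for which
$$F\le2^s,\qquad l\ge L-s,\qquad l'\ge L-s,\qquad j\in\mathcal A_s(b(R),L). \tag{3.4}$$

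**Proposition 3.2.** *The kernel of $1_RV$ is supported in $R\times R^*$ and is $O(|R|^{-1})$. Moreover $\|1_RV\|_2\lesssim2^{-c\sigma}$.*

*Proof.* With $w=(u',t,u)\in[-1,1]^{3n}$, we have
$$Vf(x)=\int e^{i\Phi(x,w)}\chi(w)\,f(x+2^{l'}u'+2^jt+2^lu)\,dw,$$
where
$$\chi(w)=\kappa_j(t)\prod_h\psi(u_h')\psi(u_h),\qquad\Phi(x,w)=\int_\gamma a+Q(x+2^{l'}u',2^jt).$$
The path $\gamma$ starts at $x$. It consists of $n$ edges parallel to the axes with total displacement $2^{l'}u'$, then a straight middle edge $2^jt$, then $n$ edges parallel to the axes with total displacement $2^lu$.

Pass to unit coordinates. The three displacements become $2^{l'-L}u'$, $2^{j-L}t$ and $2^{l-L}u$. By Lemma 2.1(i), after conjugation by $e^{iG}$ we may assume that $a$ has coefficients $O(F)$. On bounded sets, $\int_\gamma a$ is then $O(F)$-Lipschitz in the displacements. The term $Q$ is $O(M)$-Lipschitz in its base point and in $t$.

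For each $h$, at least one of $u_h',t_h,u_h$ has coefficient $1$ in the displacement. Select one and call it $v_h$, avoiding $t_h$ when possible. Let $z$ denote the remaining $2n$ variables. Replace $v$ by the endpoint $y$ of $\gamma$. This change of variables has Jacobian $1$, and the kernel becomes
$$V(x,y)=\int e^{i\Phi}\chi\,dz . \tag{3.5}$$
The assertions about support and size follow. We claim that, for every $h$ and $\mu$,
$$|V(x,y)|\lesssim(F+M)\,2^{\min(l_h,l_h')-L_h}, \tag{3.6}$$
$$|V(x,y)|\lesssim M_\mu+(F+M)\,2^{j_\mu-\underline L_\mu}, \tag{3.7}$$
$$\|1_RV\|_2\lesssim(F+M)^{-c}. \tag{3.8}$$

For (3.6), suppose that $l_h<L_h$. Then $u_h$ is one of the variables $z$. Apart from the factor $\psi(u_h)$, the integrand in (3.5) is an $O(F+M)$-Lipschitz function of $2^{l_h-L_h}u_h$. Now use $\int\psi=0$. The same argument applies to $u_h'$.

For (3.7), we may suppose that $j_\mu<\underline L_\mu$. Then all entries of $t^\mu$ are among the variables $z$. Replace $t^\mu$ by $0$ throughout the integrand, except in $\kappa_j$. The resulting integral vanishes. The replacement moves the displacements by $O(2^{j_\mu-\underline L_\mu})$ and removes terms of total size $O(M_\mu)$ from $Q$. This proves (3.7).

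For (3.8), define $E$ from (3.5) as in Lemma 2.2. It suffices to show that $F+M\lesssim1+E$. On bounded sets,
$$\Phi(x,w)=G_1(x)+G_2(y)+O(E)$$
for some polynomials $G_1$ and $G_2$. The error is a polynomial, so its derivatives are also $O(E)$.

Differentiate in $v_h$ at $w=0$. Since $Q$ vanishes to second order at $t=0$, we obtain $a_h=\partial_hG_2+O(E)$. Hence $F\lesssim1+E$, and
$$\int_\gamma a=G_2(y)-G_2(x)+O(E).$$
Setting $w=0$ gives $G_1=-G_2+O(E)$. It follows that the term $Q$ in $\Phi$ is $O(E)$. Thus $M\lesssim E$, and (3.8) is proved.

To finish, we may assume that $\sigma\ge2$. If $F+M\ge2^{\sigma/2}$, use (3.8). Otherwise the failure of (3.4) for $s=\sigma-1$ has one of two causes:

- $\min(l_h,l_h')\le L_h-\sigma$ for some $h$;
- $M_\mu<2^{1-\sigma}$ and $j_\mu\le\underline L_\mu-\sigma$ for some $\mu$.

Then (3.6) or (3.7) shows that the kernel is $O(2^{-\sigma/2})$. ∎

**Remark 3.3.** Two variants will be needed in Section 5. In both, $L=\max(l,l')$, so each $v_h$ is $u_h$ or $u_h'$.

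(i) Suppose that $j\le l$. Put $m_j(x)=\int e^{iQ(x,t)}K_j(t)\,dt$ and $V'=D_{l'}^*m_jD_l$. The formula for $V'$ is that for $V$, with the middle edge of $\gamma$ collapsed to a point and the term $Q$ retained. The proof above therefore applies to $V'$. Comparing the two integrands in (3.5) also gives, in unit coordinates,
$$|V(x,y)-V'(x,y)|\lesssim(F+M)\max_\mu2^{j_\mu-\underline L_\mu}. \tag{3.9}$$

(ii) Let $\tau$ be a function whose $C^1(R^*)$ norm in unit coordinates is at most $1$. The operator $D_{l'}^*\tau D_l$ has the same form, with no variable $t$, no term $Q$, and an extra amplitude $\tau(x+2^{l'}u')$. So (3.6) and (3.8) hold with $M=0$, and
$$\|1_RD_{l'}^*\tau D_l\|_2\lesssim\big(F\,2^{|l-l'|}\big)^{-c}. \tag{3.10}$$

### 3.3. Proof of the upper bound

Let $T=\sum_jT_j$, and fix $l,l'$. For each $j$, tile $\mathbb R^n$ by the dyadic boxes of shape $L=\max(l,l',j)$. Let $\sigma_j(x)$ be the value of $\sigma$ for the box containing $x$. Proposition 3.2 and (3.3) give
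$$|\langle D_{l'}^*TD_lf,g\rangle|\lesssim\int\sum_j2^{-c\sigma_j(x)}\,\mathfrak Mf(x)\,\mathfrak Mg(x)\,dx .$$

If $\sigma_j(x)=s$, then $|l-l'|\le s$, and there are at most $(1+s)^n$ possibilities for $L$. For each of these, Lemma 2.3(ii) allows at most $C(1+s)^kN(P)$ values of $j$. Therefore
$$\sum_j2^{-c\sigma_j(x)}\lesssim N(P)\sum_{s\ge|l-l'|}(1+s)^{n+k}2^{-cs}.$$
So $U_l=TD_l$ satisfies (3.2) with $A=CN(P)$. Lemma 3.1 and (3.1) yield $\|T\|_p\lesssim N(P)$. ∎

## 4. The lower bound and the boundedness criterion

**Lemma 4.1.** *Let $\Theta(t)$ be a real polynomial of degree at most $d$ with coefficients $O(1)$. Suppose that, for each $\mu$, some monomial involving $t^\mu$ has a coefficient of modulus at least $2^{-d}$. Then there is $\kappa$ as in §1.1 such that $\int e^{i\Theta}\kappa\ge c$. The functions $\kappa$ so obtained form a bounded subset of $C^\infty$.*

*Proof.* Fix smooth probability densities $\omega_\mu$ supported in $[-1,1]^{n_\mu}$, and let $\omega$ be their tensor product. Let $\mathbb E_\mu$ denote averaging in $t^\mu$ against $\omega_\mu$, and put
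$$\varphi=\prod_\mu(I-\mathbb E_\mu)\,e^{i\Theta}.$$
The function $\omega\overline\varphi$ has integral zero in each block. Since $\prod_\mu(I-\mathbb E_\mu)$ is an orthogonal projection in $L^2(\omega)$,
$$\int e^{i\Theta}\omega\overline\varphi=\int|\varphi|^2\omega .$$
By compactness of the set of polynomials $\Theta$, it suffices to show that this integral is nonzero. We may then take $\kappa=c\,\omega\overline\varphi$.

If the integral vanishes, then $\varphi\equiv0$ by analyticity. So $e^{i\Theta}$ is a sum of functions each independent of some block, and
$$\sum_{\epsilon\in\{0,1\}^k}(-1)^{|\epsilon|}\exp\big(i\Theta(t^1_{\epsilon_1},\dots,t^k_{\epsilon_k})\big)\equiv0 .$$
Because $\Theta$ depends on every block, any two of these $2^k$ phases have nonconstant difference. By (2.2), the exponentials are orthonormal in the mean over large cubes. This is a contradiction. ∎

### 4.1. Proof of the lower bound

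Let $(x_0,L)$ be flat, with $L\in\mathbb Z^n$, and let $R=R(x_0,L)$. Take $G$ as in Lemma 2.1(i), let $\xi_h=2^{-L_h}$, and put
$$f(y)=e^{-iG(y)+i\xi\cdot y}\,1_{3R}(y).$$
For $x\in R$ and $j\in\mathcal D(|q(x_0)|,L)$, we have $T_jf(x)=f(x)\int e^{i\Theta_j(x,t)}\kappa_j(t)\,dt$, where
$$\Theta_j(x,t)=Q(x,2^jt)+\xi\cdot2^jt+\int_{[x,\,x+2^jt]}(a-dG). \tag{4.1}$$
By flatness, $\Theta_j$ is a polynomial that is $O(1)$ on $R\times[-1,1]^n$. The last term in (4.1) vanishes when $x=x_0$.

Suppose that $j$ is maximal, and fix $\mu$. If $j_\mu=\underline L_\mu$, then $\Theta_j(x_0,\cdot)$ has a linear term in $t^\mu$ with coefficient $1$. Otherwise $|q_\alpha(x_0)|2^{j\cdot\alpha}>2^{-d}$ for some $\alpha$ with $\alpha^\mu\ne0$. So Lemma 4.1 applies to $\Theta_j(x_0,\cdot)$ and supplies $\kappa_j$.

The $x$-derivatives of $\Theta_j$ are bounded in unit coordinates. Hence $\operatorname{Re}\int e^{i\Theta_j(x,t)}\kappa_j(t)\,dt\ge c/2$ on a concentric box $c'R$ that does not depend on $j$. Let $K$ be the sum of the $K_j$ over the maximal $j$. Then $|T_{P,K}f|\gtrsim\nu(|q(x_0)|,L)$ on $c'R$, while $\|f\|_p\approx|R|^{1/p}$. This completes the proof of the Main Theorem. ∎

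### 4.2. Proof of Corollary 1.1

Let $(x,L)$ be flat and let $b=|q(x)|$. Let $J\in\mathbb Z^k$ be the largest vector with $J\le L$ and $b_\alpha2^{J\cdot\alpha}\le1$ for all pure $\alpha$. The box $R(x,J-C)$ is among those defining $\Gamma=\Gamma(P)$. So $b_\alpha2^{J\cdot\alpha}\lesssim\Gamma$ for mixed $\alpha$.

If $j$ is maximal in $\mathcal D(b,L)$ and $j_\mu<J_\mu$, then $b_\alpha2^{j\cdot\alpha}>2^{-d}$ for some mixed $\alpha$ with $\alpha^\mu\ne0$. Hence $0\le J_\mu-j_\mu\lesssim\log(2+\Gamma)$. A maximal element is determined by $k-1$ of its entries, and the upper bound follows.

Conversely, take one of the boxes defining $\Gamma$, of shape $J$. Lemma 2.1(ii) gives a flat pair $(x,L)$ with $L=J-C$, for which $b=|q(x)|$ is comparable to the suprema over the box. It suffices to show that $\nu(b,L)\gtrsim s$ whenever $\max_\alpha b_\alpha2^{L\cdot\alpha}=2^s>1$.

Let $\Pi\subset\mathbb R^k$ be the convex set defined by the same inequalities as $\mathcal D(b,L)$. Increasing the coordinates of a point one after another, each as far as possible, defines a continuous map from $\Pi$ onto its set of maximal points. That set is therefore connected.

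Any maximal point $y$ has $y_\mu\le L_\mu-s/d$ for some $\mu$. Another maximal point has $\mu$th coordinate $L_\mu$. Indeed, the pure inequalities hold at $L$, and the mixed ones hold once the other coordinates are very negative. So the maximal points have at least $cs$ different integer parts. All of these belong to $\mathcal A_C(b,L)$, and Lemma 2.3(i) gives $\nu(b,L)\gtrsim s$.

If $\Gamma(P)<\infty$, the bound for normalized kernels passes to their limits. Conversely, suppose that $T_{P,K}$ is bounded for every product kernel. By the closed graph theorem, the norms are uniformly bounded on bounded sets of product kernels. The kernels of §4.1 form such a set, so $N(P)<\infty$. ∎

## 5. Homogeneous kernels in two parameters

We now prove Theorem 1.2. Let $T=T_{P,K^{\mathcal J}}$, and put
$$m_{\le l}(x)=\sum_{j\in\mathcal J,\ j\le l}m_j(x).$$

### 5.1. Reduction to a symbol

**Lemma 5.1.** *Every finite sum $\sum_l(T-m_{\le l})D_lf_l$ has $L^p$ norm at most $C\|f\|_p$.*

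*Proof.* In the notation of §3.2, put
$$\sigma'=\max\big(\sigma,\ \min_\mu(\underline L_\mu-j_\mu)\big).$$
The operator $D_{l'}^*(T-m_{\le l})D_l$ is the sum of the terms $V$ with $j\not\le l$ and the terms $V-V'$ with $j\le l$.

If $j\not\le l$, then $\sigma'=\sigma$, since $l\ge L-\sigma$. If $j\le l$, we estimate $V$ and $V'$ separately when $\sigma\ge\sigma'/2$, and use (3.9) otherwise. In every case the term has local $L^2$ norm $O(2^{-c\sigma'})$.

Now repeat §3.3, with Lemma 2.3(iii) in place of Lemma 2.3(ii). ∎

Let $\mathcal P$ consist of the nonzero polynomials among the $\partial^\beta B_{hh'}$ and $\partial^\beta q_\alpha$. In the proof of the upper bound we discard their zero sets. Write $y\sim_\varepsilon x$ if
$$|g(y)-g(x)|\le\varepsilon|g(x)|\qquad\text{for all }g\in\mathcal P .$$
Here and below, $\varepsilon\le\frac12$.

Let $s_l(x)$ be the least real $s\ge0$ for which $(x,l-s)$ is flat. By (1.2), $s_l(y)=s_l(x)+O(\varepsilon)$ when $y\sim_\varepsilon x$.

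**Lemma 5.2.** *Let $\tau_l$ be bounded measurable functions such that*
$$|\tau_l(x)|\le A(1+s_l(x)),\qquad|\tau_l(y)-\tau_l(x)|\le A(1+s_l(x))\,\varepsilon^c\quad\text{if }y\sim_\varepsilon x .$$
*Then every finite sum $\sum_l\tau_lD_lf_l$ has $L^p$ norm at most $CA\|f\|_p$.*

*Proof.* Let $R$ have shape $\max(l,l')$, and use unit coordinates. On $R^*$,
$$s_l(x)\lesssim1+\log F+\sum_{q_\alpha\ne0}\log^+\frac{b_\alpha(R)}{|q_\alpha(x)|}.$$
By (2.1), the last sum has bounded moments of every order. Also $x+v\sim_{|v|^{1/2}}x$ for small $v$, except for $x$ in a set of measure $O(|v|^c)$. Hence
$$\|\tau_l\|_{L^{r'}(R^*)}+\sup_{|v|\le1}|v|^{-c}\|\tau_l(\cdot+v)-\tau_l\|_{L^{r'}(R^*)}\lesssim A(1+\log F).$$

Put $Z=F\,2^{|l-l'|}$. Mollifying at scale $Z^{-\theta}$, we write $\tau_l=\tau'+\tau''$, where
$$\|\tau'\|_{C^1}\lesssim A(1+\log F)Z^{(n+1)\theta},\qquad\|\tau''\|_{L^{r'}}\lesssim A(1+\log F)Z^{-c\theta}.$$
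For small fixed $\theta$, (3.10) and interpolation show that $1_RD_{l'}^*\tau'D_l$ has $L^r\to L^{r'}$ norm $O(AZ^{-c})$.

By Hölder's inequality in (3.5), the kernel of $1_RD_{l'}^*\tau''D_l$ has $L^{r'}(dx\,dy)$ norm at most $C\|\tau''\|_{L^{r'}}$. So this operator satisfies a bound of the same form. Summing over $R$ gives (3.2), and Lemma 3.1 applies. ∎

### 5.2. Evaluation of the symbol

In this subsection $x$ is fixed, and the coefficients $q=(q_\alpha)$ are the variables. For $q_\alpha\ne0$, let $\ell_\alpha$ be the line $\{y\in\mathbb R^2:|q_\alpha|2^{y\cdot\alpha}=1\}$. For $Q_e\ne0$, let $\ell_e$ be the line on which $\max_{\alpha\parallel e}|q_\alpha|2^{y\cdot\alpha}=1$. It is one of the $\ell_\alpha$.

Let $\mathcal I$ be a product of finite intervals of integers, with convex hull $\overline{\mathcal I}$. The *$e$-edge* is the segment
$$\{y\in\ell_e\cap\overline{\mathcal I}:\ |q_\alpha|2^{y\cdot\alpha}\le1\text{ for all }\alpha\nparallel e\}.$$
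Let $X_e$ be its projection on the first axis, and let $\lambda_e$ be the length of $X_e$. We put $\lambda_e=0$ if the edge is empty or $Q_e=0$.

**Lemma 5.3.** *We have*
$$\sum_{j\in\mathcal I}m_j=\sum_eI_e\lambda_e+\rho,\qquad|I_e|+|\rho|\lesssim1 .$$
*If each $q_\alpha$ is changed by at most $\varepsilon|q_\alpha|$, then $\lambda_e$ changes by $O(\varepsilon)$, and $I_e$ and $\rho$ change by $O(\varepsilon^c)$.*

*Proof.* The lines that cut off the $e$-edge are uniformly transverse to it. This gives the assertion about $\lambda_e$.

Let $m_j^e=\int e^{iQ_e}K_j$ and $M^e(j)=\sum_{\alpha\parallel e}|q_\alpha|2^{j\cdot\alpha}$. By cancellation and (2.2),
$$|m_j|\lesssim\min(M_1,M_2,M^{-c}),\qquad|m_j^e|\lesssim\min\big(M^e,(M^e)^{-c}\big). \tag{5.1}$$
Under the perturbation, $m_j$ changes by at most $C\min(\varepsilon M,M^{-c})\lesssim\varepsilon^{c'}$, and the same holds for $m_j^e$. Summing in $j_2$ proves the assertions about $I_e$.

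Next,
$$\sum_{j_2\in\mathbb Z}m_j^e=I_e\qquad\text{for every }j_1. \tag{5.2}$$
Indeed, the dilation $(t^1,t^2)\mapsto(2t^1,2^{-e_1/e_2}t^2)$ preserves $Q_e$ and $K(t)\,dt$. It shifts $j_1$ by one and dilates the partition of unity in $t^2$. The latter change affects a partial sum only at its two extreme scales, whose contributions tend to zero as in (5.1).

Let $\mathcal Z$ be the set of intersection points of nonparallel pairs among the lines $\ell_\alpha$ and the four lines bounding $\overline{\mathcal I}$. It has bounded cardinality. Put
$$\rho_j=1_{\mathcal I}(j)\,m_j-\sum_e1_{X_e}(j_1)\,m_j^e,\qquad\delta=\operatorname{dist}(j,\mathcal Z).$$
We claim that
$$|\rho_j|\lesssim2^{-c\delta}. \tag{5.3}$$

We may assume that $\delta$ is large. There is $c_0>0$ such that those of our lines which meet the disc $\Delta$ of radius $c_0\delta$ about $j$ are all parallel. Fix $c_1\ll c_0$, and say that $j$ is *close to $e$* if $\operatorname{dist}(j,\ell_e)\le c_1\delta$. This happens for at most one $e$. For all other $e$, (5.1) gives $|m_j^e|\lesssim2^{-c\delta}$.

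Suppose first that $j$ is close to no direction. Fix $c_2\ll c_1$. By (5.1), the claim holds unless $M\le2^{c_2\delta}$ and $M_1,M_2\ge2^{-c_2\delta}$. In that event there are $\alpha$ and $\tilde\alpha$, with $\alpha^1\ne0$ and $\tilde\alpha^2\ne0$, whose lines pass within $c_2\delta+C$ of $j$. These lines are parallel, so $\alpha\parallel e$ for some direction $e$. But then $2^{-c_2\delta}\lesssim M^e\le2^{c_2\delta}$, and $j$ is close to $e$, a contradiction.

Now suppose that $j$ is close to $e$. The point of $\ell_e$ with first coordinate $j_1$ lies in $\Delta$, and no line transverse to $\ell_e$ meets $\Delta$. There are two cases.

- If $j_1\in X_e$, then $j\in\mathcal I$ and $|q_\alpha|2^{j\cdot\alpha}\le2^{-c_0\delta}$ for all $\alpha\nparallel e$. Hence $|m_j-m_j^e|\lesssim2^{-c_0\delta}$.
- If $j_1\notin X_e$, then either $j\notin\mathcal I$ or $M(j)\ge2^{c_0\delta}$.

This proves (5.3).

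By (5.2),
$$\rho=\sum_j\rho_j+\sum_eI_e\big(\#(X_e\cap\mathbb Z)-\lambda_e\big),$$
so $\rho$ is bounded. When $q$ is perturbed, keep the sets $X_e$ and $\mathcal Z$ fixed. This identity and (5.3) remain valid. Hence $\rho$ changes by at most
$$C\varepsilon^c+C\sum_j\min\big(\varepsilon^c,\,2^{-c\operatorname{dist}(j,\mathcal Z)}\big)\lesssim\varepsilon^{c'}.\qquad∎$$

### 5.3. The upper bound in Theorem 1.2

Assume that $S=S(P,K)$ is finite. Lemma 5.3, applied to $\mathcal I=\{j\in\mathcal J:j\le l\}$, gives
$$m_{\le l}(x)=\sum_eI_e(x)\lambda_{e,l}(x)+\rho_l(x).$$
Lemma 5.2 applies to $\rho_l$. By Lemma 5.1, it remains to treat $I_e\lambda_{e,l}$ for each of boundedly many directions $e$. We first show that
$$|I_e(x)|\,(1+\lambda_{e,l}(x))\lesssim1+S+s_l(x). \tag{5.4}$$

Write $\lambda=\lambda_{e,l}(x)$. Since $I_e$ is bounded, we may assume that $\lambda\ge C(1+s_l(x))$ with $C$ large. Let $y$ be the midpoint of the $e$-edge. By transversality, $y\le l-c\lambda$, and $|q_\alpha(x)|2^{y\cdot\alpha}\le2^{-c\lambda}$ for $\alpha\nparallel e$.

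Let $L$ be the integer part of $y+c'\lambda$, with $c'$ small. Then $L\le l-s_l(x)$, so $(x,L)$ is flat. At scale $L$ the monomials with $\alpha\nparallel e$ have size at most $1$, while $\log M^e(L)\gtrsim\lambda$. Thus $|I_e(x)|\lambda\lesssim S$, which proves (5.4).

The product $I_e\lambda_{e,l}$ need not have the regularity required in Lemma 5.2. We therefore replace $I_e$ by the majorant
$$W(x)=\inf_l\frac{1+S+s_l(x)}{1+\lambda_{e,l}(x)} .$$
We have $0<W\le1+S$, and $|I_e|\lesssim W$ by (5.4). If $y\sim_\varepsilon x$, then each numerator and denominator changes by a factor $1+O(\varepsilon)$, and hence so does $W$.

Therefore $\tau_l=W\lambda_{e,l}$ satisfies the hypotheses of Lemma 5.2 with $A=C(1+S)$. Since
$$\sum_lI_e\lambda_{e,l}D_lf_l=\frac{I_e}W\sum_l\tau_lD_lf_l,$$
we conclude that $\|T\|_p\lesssim1+S$.

### 5.4. The lower bound in Theorem 1.2

Take $e$ and $(x_0,L)$ as in the definition of $S$, with $\iota=|I_e(x_0)|>0$. Let $H=\log(2+M^e(L))$, computed at $x_0$. Choose an integer $s\approx C\log(2+1/\iota)$, with $C$ large. Put $L'=L-s$ and $R=R(x_0,L')$.

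By flatness, $|q_\alpha(x)-q_\alpha(x_0)|\lesssim2^{-s}|q_\alpha(x_0)|$ on $R$. So $|I_e(x)|\ge\iota/2$ on $R$, by Lemma 5.3.

Let $\mathcal J=\{j:-Z\le j\le L'\}$, with $Z$ very large. For $x\in R$, the edges in directions other than $e$ are empty, and $\lambda_e\ge cH-Cs$. Since $\iota s\lesssim1$, Lemma 5.3 gives
$$\Big|\sum_{j\in\mathcal J}m_j(x)\Big|\ge c\,\iota H-C\qquad(x\in R).$$

Test $T$ on $f=e^{-iG}1_{3R}$. Then $T_jf(x)=f(x)\widetilde m_j(x)$ on $R$, where $\widetilde m_j$ is formed with the phase (4.1) and $\xi=0$. We have
$$|\widetilde m_j-m_j|\lesssim\max_\mu2^{j_\mu-L'_\mu}.$$
Both $m_j$ and $\widetilde m_j$ are $O((1+M)^{-c})$, and both are $O(M_\mu+2^{j_\mu-L_\mu'})$ for each $\mu$.

Consequently $|\widetilde m_j-m_j|\lesssim2^{-cs'}$, unless $j$ is one of the $O((1+s')^2)$ elements of $\mathcal A_{s'}(|q(x)|,L')$ counted in Lemma 2.3(iii). This holds for every integer $s'\ge0$, so $\sum_j|\widetilde m_j-m_j|\lesssim1$. Hence $|Tf|\ge c\,\iota H-C$ on $R$, and Theorem 1.2 follows. ∎

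## 6. The operators associated with $\mathrm{SL}(2,\mathbb R)\ltimes\mathrm H^m$

Let $g$ be a real polynomial of degree at most $m$, and let $\beta(t)=(1+t^2/4)^{1/2}$. For $x,y\in\mathbb R^2$, put
$$\Psi(x,y)=(x_1-y_1)(x_2^2+y_2^2)-(x_2-y_2)g(x_1+y_1),\qquad\Xi(x,y)=x_2+y_2+g'(x_1+y_1).$$
The operator studied in [2] is
$$\mathcal O^Rf(x)=\int_{|x_1-y_1|\le R}e^{i\gamma\Psi(x,y)}\,\frac{\sin\big(\beta(x_1-y_1)|\Xi(x,y)|(x_2-y_2)\big)}{\beta(x_1-y_1)(x_2-y_2)}\,f(y)\,dy .$$
It is not of the form $T_{P,K}$. However, the field $B$ associated with $\Psi$ is a multiple of $\Xi(x,x)$, and its flux supplies an orthogonality estimate that was missing in [2]. In this section, constants depend on $m$ and $\gamma_0$.

**Theorem 6.1.** *If $\min(1,m/2)\le|\gamma|\le\gamma_0$ and $R\ge100$, then $\|\mathcal O^R\|_2\lesssim1$.*

*Proof.* By [2, Lemma 3.4, Theorem 4.1 and §5],
$$\|\mathcal O^R\|_2\lesssim1+\sup_{M,L\in\mathbb Z}\Big\|\sum_j\mathcal W_j^{M,L}\Big\|_2 .$$
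Here $j$ runs over a subset of $\mathbb Z^2$, and $\mathcal W_j=\mathcal W_j^{M,L}$ has a kernel of the form $2^{-j_1-j_2}e^{i\gamma\Psi}w_j$. Write $\ell=M+j_1+j_2$. The following properties are contained in [2, (5.3.1), (5.14), (6.5), (6.6), (6.24), §7.4].

(a) $\|\mathcal W_j\|_2\lesssim2^{-|\ell|/4}$.

(b) On the support of $w_j$, we have $|x_\mu-y_\mu|\le2^{j_\mu+1}$, $|\Xi|\approx2^M$ and $|\Xi|\ge2^{j_2+9}$.

(c) $|w_j|\lesssim1$, and the first derivatives of $w_j$ in $x_\mu$ and $y_\mu$ are $O((1+2^\ell)2^{-j_\mu})$.

Let $j$ and $j'$ have the same value of $\ell$, with $s=j_1-j_1'=j_2'-j_2>0$. In the integral giving the kernel of $\mathcal W_j^*\mathcal W_{j'}$ at $(y,z)$, substitute $x=(z_1+u_1,\,y_2+u_2)$. Up to a bounded factor, the kernel becomes an average over $u$ of
$$2^{-j_1-j_2'}\,e^{i\gamma(\Psi(x,z)-\Psi(x,y))}\,\overline{w_j(x,y)}\,w_{j'}(x,z).$$

By (b), we may restrict $y$ and $z$ to a box with sides $C2^{j_1}$ and $C2^{j_2'}$. Use unit coordinates, and fix $u$, $y_1$ and $z_2$. It suffices to bound the resulting operator from functions of $z_1$ to functions of $y_2$.

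By (c), the first amplitude is $O(1+2^\ell)$-Lipschitz in $z_1$. By the fundamental theorem of calculus, it is a superposition, of total mass $O(1+2^\ell)$, of products of a bounded function of $z_1$ and a bounded function of $y_2$. The same holds for the second amplitude, which is Lipschitz in $y_2$. So both amplitudes may be removed at the cost of a factor $C(1+2^\ell)^2$.

In the original coordinates,
$$\partial_{z_1}\partial_{y_2}\big(\Psi(x,z)-\Psi(x,y)\big)=-2\big(x_2+y_2+g'(x_1+z_1)\big)=-2\big(\Xi(x,z)+y_2-z_2\big).$$
Where the product of the amplitudes is nonzero, $|y_2-z_2|\le2^{j_2'+2}$. By (b), the derivative then has size about $2^M$. In unit coordinates this size is $2^{M+j_1+j_2'}=2^{\ell+s}$. Lemma 2.2 and (a) now give
$$\|\mathcal W_j^*\mathcal W_{j'}\|_2\lesssim\min\big(2^{-|\ell|/2},\,2^{3|\ell|-cs}\big).$$

Since $\Psi$ is antisymmetric, the same bound holds for $\mathcal W_j\mathcal W_{j'}^*$. By the Cotlar–Stein lemma, the sum of the $\mathcal W_j$ with a given $\ell$ has norm $O((1+|\ell|)2^{-|\ell|/4})$. Summing over $\ell$ proves the theorem. ∎

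By the Plancherel argument of [2, §§2.6–2.8], the distributions $D_R$ used there to disprove weak amenability therefore define uniformly bounded convolution operators.
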